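# Embedded Minimal Surfaces in Coxeter Simplices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct embedded minimal surfaces invariant under the reflection group of any compact Coxeter simplex in $S^n$, $\mathbb R^n$ or $\mathbb H^n$, $n\ge3$. The fundamental piece can have arbitrarily many sides and holes, while its area stays bounded. Its combinatorial type can be prescribed, subject to one condition on three of the mirrors. In dimension three this realizes every polygon that meets all four mirrors and is not a connected sum of two such polygons.

## 1. Introduction

A minimal surface that meets the walls of a kaleidoscope orthogonally extends by reflection to a complete surface. Examples go back to Schwarz and Neovius, and A. Schoen found many more. Existence proofs based on the conjugate surface were given by Smyth [Sm] and Karcher [Ka] in $\mathbb R^3$, by Karcher, Pinkall and Sterling [KPS] in $S^3$, following Lawson [La], and by Polthier [Po] in $\mathbb H^3$.

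The difficulty grows with the number of sides of the fundamental piece. An $N$-gon in a Euclidean tetrahedron has $N-4$ periods to close, and problems with several periods have mostly been treated numerically (see [KaPo]). In $S^3$, Bobenko, Heller and Schmitt [BHS] raise the problem of constructing surfaces with $N\ge5$, and conjecture that every pentagon occurs. The strongest existence theorem known to us is due to Karpukhin, Kusner, McGrath and Stern [KKMS]. It allows arbitrarily many sides and holes in $S^3$, provided one mirror is orthogonal to all the others. This excludes every irreducible group.

Here we close all the periods at once. We minimize energy among maps that send each edge to its mirror, and then maximize over conformal structures. We obtain the following:

1) In every compact Coxeter tetrahedron of $S^3$, $\mathbb R^3$ or $\mathbb H^3$, every prime polygon is the fundamental piece of an embedded minimal surface. In particular every $N\geq4$ occurs. Any number of holes may be added (Theorems 4.1 and 4.2).

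2) In every dimension, the same is true of any genus-zero piece that meets all the mirrors, and meets three of them in three consecutive blocks along one boundary curve. Its area is less than that of a two-dimensional face of the simplex (Theorem 3.1).

3) For $n\ge4$, the number of linearly full embedded minimal surfaces in $S^n$ with area below $2^n\pi$ grows at least exponentially along an arithmetic progression of genera. In $S^4$ and $S^5$, every sufficiently large genus occurs with bounded area (Theorems 5.1 and 5.2).

We do not treat composite polygons, or spherical groups whose chamber is not a simplex.

Maximizing over conformal structures, with compactness supplied by a strict inequality, is familiar from eigenvalue optimization ([FrSc], [Pe], [KKMS]). From [KKMS] we take the idea that failure of this inequality forces a limit map to identify two points. Our embeddedness proof is a nodal argument in the tradition of Radó, Cheng [Ch], and Fraser and Schoen [FrSc]. Signs of conormal derivatives take the place of Courant's theorem.

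## 2. Tools

### 2.1 Coxeter Simplices

Let $M$ be the space form of dimension $n\ge3$ and curvature $\kappa\in\{1,0,-1\}$. We view it as the unit sphere, the hyperplane $\{x_0=1\}$, or the hyperboloid in $V=\mathbb R^{n+1}$. Let $K\subset M$ be a compact simplex with facets $F_1,\dots,F_{n+1}$ and dihedral angles $\pi/m_{ij}$, where the $m_{ij}\ge2$ are integers. Let $G$ be the group generated by the reflections $s_i$ in the facets.

Write $v_i$ for the vertex opposite $F_i$, and $\nu_i\in V$ for the inward unit normal of $F_i$. Let $\lambda_i$ be the linear function that vanishes on $F_i$ and has $\lambda_i(\nu_i)=1$. Then
$$\lambda_j(\nu_i)=-\cos(\pi/m_{ij})\le0\qquad(i\ne j).$$

We use the following standard facts [ViSh]. Each orbit of $G$ meets $K$ exactly once, and the stabilizer of $x\in K$ is generated by the $s_i$ with $x\in F_i$. For a proper subset $\Lambda$ of the indices, the group $G_\Lambda=\langle s_i:i\in\Lambda\rangle$ is finite, and $\lambda_j\ge0$ on $G_\Lambda K$ for $j\notin\Lambda$. The matrix $(\lambda_j(\nu_i))_{i,j\in\Lambda}$ is positive definite, and its inverse has nonnegative entries. When $\kappa=1$ this also holds for the full matrix.

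**Lemma 2.1.**

1) *If a linear function $\ell\ne0$ vanishes at an interior point of $K$, then some $\ell(\nu_i)$ is positive and some is negative.*

2) *The linear function $\ell_c$ with $\ell_c(v_c)=1$ and $\ell_c(\nu_i)=0$ for $i\ne c$ is positive on $K\setminus F_c$.*

3) *Within distance $\delta$ of $K$, for small $\delta$, the nearest-point projection $\rho$ to $K$ has local Lipschitz constant $1+O(\delta^2)$. It maps $\{\lambda_i=0\}$ into $F_i$.*

**Proof.** 1) An interior point $x$ satisfies $\kappa x=\sum t_i\nu_i$ with all $t_i>0$. For $\kappa=1$, use the inverse matrix. For $\kappa=0$, take the volumes of the facets. For $\kappa=-1$, pair the equation with $v_i$. Thus $\sum t_i\ell(\nu_i)=0$. The terms are not all zero, since $x$ and the $\nu_i$ span $V$.

2) For $\kappa=0$ and $\kappa=-1$, the function is $1$ and $\cosh\operatorname{dist}(v_c,\cdot)$ respectively. For $\kappa=1$ it is a nonnegative combination of the $\lambda_i$ in which $\lambda_c$ appears.

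3) The Lipschitz bound holds for any convex set. Write $x=\alpha\rho(x)-\sum t_j\nu_j$, where $\alpha>0$, $t_j\ge0$, and the sum runs over the facets containing $\rho(x)$. If $\rho(x)\notin F_i$, this gives $\lambda_i(x)>0$. $\square$

### 2.2 Labeled Surfaces

A *labeled surface* $\Sigma$ is a compact connected surface of genus zero, with nonempty boundary divided into open *edges* by finitely many *corners*. An edge may be a whole circle. Each edge has a label in $\{1,\dots,n+1\}$, and the two labels at a corner differ. Let $\Lambda(p)$ be the set of labels at $p$, so that $\Lambda(p)$ is empty at interior points. A *type* is a labeled surface up to homeomorphism.

We call $\Sigma$ *triangular* if all labels occur and, after renumbering the facets, the following holds:

> One boundary circle is divided into three arcs $I_1,I_2,I_3$, and for $a=1,2,3$ every edge labeled $a$ lies in $I_a$.

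We call this circle the *outer circle*. The labels in $J=\{4,\dots,n+1\}$ may appear anywhere. We put $T=\bigcap_{j\in J}F_j$, which is a triangle with sides $T\cap F_a$.

Define $\hat\Sigma=G\times\Sigma/\!\sim$, where $(g,p)\sim(gh,p)$ for $h\in G_{\Lambda(p)}$. When all labels occur, this is a connected orientable surface without boundary. If $\Sigma$ has $b$ boundary circles, each copy of $\Sigma$ contributes
$$\chi_0=2-b-\frac12\sum_{\text{corners}}\Big(1-\frac1{m_{ij}}\Big)\tag{2.1}$$
to the Euler characteristic.

A conformal structure on $\Sigma$ induces one on $\hat\Sigma$. Near a boundary point we use a coordinate $\zeta$ on $\hat\Sigma$ in which $\Sigma$ is the sector $0\le\arg\zeta\le\pi/m$. Here $m=m_{ij}$ at a corner and $m=1$ on an edge. We write $\partial_\perp$ for the inward normal derivative.

**Example.** A labeled disk is described by a cyclic word. For $n=3$, the words $1234$ and $14124243$ are triangular. The word $123432$ is not, for any numbering of the facets.

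### 2.3 Maps of Least Energy

Fix a conformal structure on $\Sigma$. An $H^1$ map $X:\Sigma\to K$ is *admissible* if it sends each edge labeled $i$ into $F_i$. Let $E(\Sigma)$ be the infimum of $E(X)=\frac12\int_\Sigma|dX|^2$ over admissible maps. We call a map attaining it a *minimizer*.

**Lemma 2.2.** *Let $\Sigma$ be triangular.*

1) *Minimizers exist, and $0<E(\Sigma)\le\operatorname{Area}(T)$.*

2) *The equivariant extension of a minimizer to $\hat\Sigma$ is harmonic and real analytic.*

3) *The tensors $\langle dX,dX\rangle$ of the minimizers form a convex set.*

**Proof.** 1) Fill the inner circles with disks, and map the resulting disk conformally onto $T$, taking $I_a$ to $T\cap F_a$. The restriction to $\Sigma$ is admissible and has energy at most $\operatorname{Area}(T)$. The direct method now gives a minimizer. No constant map is admissible, so $E(\Sigma)>0$.

2) Let $\xi$ be a bounded $H^1$ vector field along a minimizer $X$, tangent to $\{\lambda_i=0\}$ on the edges labeled $i$. Put $X_t=\exp_X(t\xi)$. By Lemma 2.1, $\rho\circ X_t$ is admissible and
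$$E(X)\le E(\rho\circ X_t)\le(1+O(t^2))E(X_t).$$
So the first variation vanishes. Summing a compactly supported field on $\hat\Sigma$ over $G$ produces such a $\xi$. The extension is therefore weakly harmonic. Weakly harmonic maps from surfaces are smooth [He], and here analytic.

3) Let $X$ and $X'$ be minimizers. First suppose $\kappa\le0$, and let $d=\operatorname{dist}(X,X')$. Put $w=d^2/2$ if $\kappa=0$, and $w=\cosh d$ if $\kappa=-1$. The harmonic map equation gives $\Delta w\ge|dX-dX'|^2$, where tangent spaces are identified by parallel transport. Since $w$ is $G$-invariant, it attains its maximum and is constant. Hence the two tensors agree.

Now let $\kappa=1$, and give the closed surface $\hat\Sigma$ an invariant conformal metric. The components of the Coxeter diagram split $V=\bigoplus V_\alpha$ orthogonally, and split the cone over $K$ into cones $\mathcal C_\alpha$. Consider
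$$Q(Z)=\int_\Sigma|dZ|^2-|dX|^2|Z|^2$$
on maps $Z:\Sigma\to V_\alpha$ with $\lambda_i(Z)=0$ on the edges labeled $i$. Its eigenfunctions extend smoothly and equivariantly to $\hat\Sigma$.

Let $Z\neq0$ be a first eigenfunction, and let $\rho$ now be the nearest-point projection of $V_\alpha$ to $\mathcal C_\alpha$. It preserves the hyperplanes $\{\lambda_i=0\}$, as in Lemma 2.1. It is also piecewise an orthogonal linear projection. So both $Q$ and the squared $L^2$ norm are additive for the decomposition $Z=\rho Z+(Z-\rho Z)$. It follows that $\rho Z$ is a first eigenfunction or zero. Replacing $Z$ by $-Z$ if necessary, we may assume $\rho Z\not\equiv0$.

Each $\lambda_i(\rho Z)$ is either positive in the interior of $\Sigma$ or identically zero. Suppose it is zero and $m_{ij}>2$. On an edge labeled $j$, the vector $\partial_\perp(\rho Z)$ is a multiple of $\nu_j$, and applying $\lambda_i$ shows that it vanishes. Hopf's lemma then gives $\lambda_j(\rho Z)\equiv0$. Moving through the connected diagram of $V_\alpha$, we would get $\rho Z\equiv0$. Hence $\rho Z$ maps the interior of $\Sigma$ into the interior of $\mathcal C_\alpha$, and so $\rho Z=Z$.

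In particular no nonzero first eigenfunction has an interior zero. As each has a definite sign in the coordinates $\lambda_i$ of $V_\alpha$, the first eigenspace is spanned by a single such map $Z_\alpha$.

Its eigenvalue is nonnegative. Indeed, if the component $X_\alpha$ of $X$ is nonzero, it is an eigenfunction with eigenvalue $0$. Since $\int\langle X_\alpha,Z_\alpha\rangle>0$, the first eigenvalue is $0$. If $X_\alpha\equiv0$, then $X_t=(X+tZ_\alpha)/|X+tZ_\alpha|$ is admissible for $t>0$, and
$$0\le2E(X_t)-2E(X)\le t^2Q(Z_\alpha)+O(t^4).$$

Every admissible $X'$ satisfies $\sum_\alpha Q(X'_\alpha)=2E(X')-2E(X)$. The minimizers are therefore exactly the maps $\sum c_\alpha Z_\alpha$ of unit length, where $c_\alpha\ge0$ and the sum runs over the factors with eigenvalue $0$. Both the squared length and the tensor depend linearly on the numbers $c_\alpha^2$. $\square$

For a minimizer $X$ and a linear function $\ell$, we thus have
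$$\Delta(\ell\circ X)+\kappa|dX|^2\,\ell\circ X=0\ \text{ on }\hat\Sigma,\qquad \partial_\perp X\in\mathbb R\nu_i\ \text{ on edges labeled }i.\tag{2.2}$$

### 2.4 Changing the Conformal Structure

Let $\gamma_t$ be a smooth family of metrics on a triangular $\Sigma$, defined for $t$ near $0\in\mathbb R^d$ and independent of $t$ outside an interior disk $B$. The function $e(t)=E(\Sigma,\gamma_t)$ is Lipschitz. Let $D(X)$ be the gradient in $t$ of $E(X,\gamma_t)$. It depends linearly on the restriction of $\langle dX,dX\rangle$ to $B$.

**Lemma 2.3.**

1) *If $e(t)-c|t|^2$ has a local maximum at $t$, then some minimizer for $\gamma_t$ has $D(X)=2ct$.*

2) *Given $\gamma_0$ and $B$, the family can be chosen so that every minimizer for $\gamma_0$ with $D(X)=0$ is weakly conformal.*

**Proof.** 1) Fix $h\in\mathbb R^d$, and let $X_s$ be a minimizer for $\gamma_{t+sh}$. Then
$$e(t+sh)\ge e(t)+sD(X_s)\cdot h-O(s^2).$$
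As $s\downarrow0$, a subsequence converges to a minimizer $X$ for $\gamma_t$. The convergence is strong in $H^1$, because the energies converge. Hence $(D(X)-2ct)\cdot h\le0$. The values of $D$ on minimizers form a compact set, which is convex by Lemma 2.2. We have shown that no hyperplane strictly separates it from $2ct$.

2) The Hopf differential of a minimizer is holomorphic on $\hat\Sigma$, with $G$-invariant real part. Such differentials form a finite-dimensional real space, with basis $\Phi_1,\dots,\Phi_d$. Take $\gamma_t=\gamma_0+\eta\sum t_k\operatorname{Re}\Phi_k$, where $\eta\ge0$ is a bump function in $B$. Then $D(X)=0$ forces the Hopf differential to vanish where $\eta>0$, and hence everywhere. $\square$

A *neck* is a conformally embedded $[0,L]\times\Theta$ of one of two kinds. Either $\Theta$ is the unit circle, or $\Theta=[0,\pi]$ and the two long sides lie in edges with labels $i$ and $j$, possibly equal. Put $F=K$ in the first case and $F=F_i\cap F_j$ in the second. We take averages and interpolate in the coordinates $\lambda_i/\sum_k\lambda_k$. These identify $K$ with a Euclidean simplex in a bi-Lipschitz way.

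**Lemma 2.4.** *Suppose an admissible map has $\int_\Theta|\partial_\theta X|^2=\epsilon$ on the cross-section $\{s\}\times\Theta$. Then this trace has an admissible extension to $[s,\infty)\times\Theta$ with energy at most $C\epsilon$, equal to a point of $F$ beyond $s+1$. The constant $C$ depends only on $K$.*

**Proof.** The trace has length $O(\sqrt\epsilon)$, and in the second case it meets both $F_i$ and $F_j$. So it lies within $O(\sqrt\epsilon)$ of a point of $F$. Interpolate linearly to that point. $\square$

## 3. Existence of the Fundamental Piece

**Theorem 3.1.** *Let $K$ be a compact Coxeter simplex in $M$, and let $\Sigma$ be a triangular labeled surface. Then there is a proper $G$-equivariant minimal embedding $X:\hat\Sigma\to M$ with $X^{-1}(K)=\Sigma$. Its image lies in no totally geodesic hypersurface, and*
$$\operatorname{Area}X(\Sigma)<\operatorname{Area}(T).$$

**Proof.** The proof has two parts. We first show that every weakly conformal minimizer is an embedding. We then show by induction that $E(\Sigma)$ attains its maximum over conformal structures. The first part, applied to simpler types, is what prevents a maximizing sequence from degenerating.

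Let $X$ be a weakly conformal minimizer, extended to $\hat\Sigma$.

*Claim 1:* For $p\in\Sigma$, we have $X(p)\in F_i$ if and only if $i\in\Lambda(p)$. Moreover $dX\ne0$ on $\partial\Sigma$.

*Proof of claim:* Put $u_i=\lambda_i\circ X$. If $u_i\equiv0$, then $\partial_\perp X=0$ on an edge labeled $i$, by (2.2). Conformality gives $dX=0$ along that edge. This is impossible, as the branch points of a nonconstant conformal harmonic map are isolated.

If $i\notin\Lambda(p)$, then $u_i\ge0$ on a neighborhood of $p$ in $\hat\Sigma$. The strong maximum principle gives $u_i(p)>0$. If $i\in\Lambda(p)$, then $u_i\geq0$ on a half-disk at $p$ bounded by the fixed curve of $s_i$. Hopf's lemma gives $du_i(p)\ne0$. This proves the claim.

Thus $\partial_\perp X$ is a positive multiple of $\nu_i$ on the edges labeled $i$. At a corner with labels $i,j$, the differential $dX$ maps the tangent sector of $\Sigma$ onto the sector $\{\lambda_i\geq 0,\lambda_j\ge0\}$ of $\operatorname{span}(\nu_i,\nu_j)$.

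Let $W=\operatorname{span}(\nu_j:j\in J)$. Let $Y$ be the image of $X$ in the three-dimensional space $V/W$, and let $\mathcal L$ be the dual of $V/W$. If $\{a,b,c\}=\{1,2,3\}$ and $c\notin\Lambda(p)$, then $\ell_c(X(p))>0$. Therefore
$$Y(p),\ \nu_a,\ \nu_b\quad\text{form a basis of }V/W.\tag{3.1}$$
In particular $Y(p)\ne0$. Let $y(p)$ be its direction, a point in the sphere of rays of $V/W$.

For $\ell\in\mathcal L$ put $f=\ell\circ X$. Call a label $a\in\{1,2,3\}$ *positive* if $\ell(\nu_a)<0$, so that $f$ increases outward along the edges labeled $a$. Call it *negative* if $\ell(\nu_a)>0$.

*Claim 2:* Suppose $\ell\ne0$ and $f$ vanishes at an interior point of $\Sigma$. Then there are labels of both signs, and every component of $\{f>0\}\subset\Sigma$ meets an edge with a positive label.

*Proof of claim:* The first statement is Lemma 2.1. It implies $f\not\equiv0$, so $f$ changes sign. Suppose a component $U$ meets no positive edge. Choose a positive label $c$, and put $h=\ell_c\circ X\ge0$. The boundary of $U$ is piecewise analytic, and (2.2) gives
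$$\int_{\partial U}(h\,\partial_\perp f-f\,\partial_\perp h)=0.$$
Where $f=0$, the integrand is $h\,\partial_\perp f\ge0$. It is positive almost everywhere on the nodal arcs in the interior of $\Sigma$. Where $f>0$, we are on an edge whose label is not positive. There $\partial_\perp f\ge0$ and $\partial_\perp h=0$. So the integral is positive, a contradiction. This proves the claim.

*Claim 3:* On the interior of $\Sigma$, the map $y$ is an injective local diffeomorphism.

*Proof of claim:* Complete $\Sigma$ to an oriented sphere by attaching disks. Divide the disk attached to the outer circle into three sectors, the cones over $I_1,I_2,I_3$ from its center $q$.

For $\ell$ as in Claim 2, let $\Omega_\ell$ be the union of three sets:

- the interior points of $\Sigma$ where $f>0$;
- the points of positive edges where $f>0$;
- the interior of the union of the sectors with positive labels.

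There are one or two positive sectors, and any two sectors are adjacent. By Claim 2, $\Omega_\ell$ is open and connected. It is disjoint from $\Omega_{-\ell}$, and $q$ is accessible from both sets.

Suppose $f$ and $df$ both vanish at an interior point $p$. The leading term of $f$ there is a harmonic polynomial of degree at least two. So there are four short segments from $p$ on which the signs of $f$ alternate. Join the positive ones in $\Omega_\ell$ and the negative ones in $\Omega_{-\ell}$. This gives two closed curves on the sphere that meet only at $p$ and cross there, which is impossible. Hence $y$ is a local diffeomorphism.

Now suppose $y(p)=y(p')$ for distinct interior points. The functions in $\mathcal L$ that vanish at $Y(p)$ form a plane $\mathcal L'$. For $\ell\in\mathcal L'\setminus\{0\}$, choose an embedded tripod with feet $p,p',q$, lying otherwise in $\Omega_\ell$. Let $\sigma(\ell)=\pm1$ record the cyclic order of its legs at the center.

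A tripod for $\ell$ and a tripod for $-\ell$ together form a theta graph. The cyclic orders at the two vertices of a theta graph in the sphere are opposite. Hence $\sigma(\ell)$ does not depend on the tripod, and $\sigma(-\ell)=-\sigma(\ell)$.

Choose the legs transverse to the nodal line at $p$ and $p'$. The same tripod then serves for all nearby elements of $\mathcal L'$, because positive labels stay positive. So $\sigma$ is locally constant on the connected set $\mathcal L'\setminus\{0\}$. This contradiction proves the claim.

*Claim 4:* The map $X$ is injective on $\Sigma$.

*Proof of claim:* Suppose $X(p)=X(p')$ with $p\ne p'$. By Claims 1 and 3, both are boundary points, with the same set of labels $\Lambda$. We show that $y$ takes a common value at interior points near $p$ and near $p'$, contrary to Claim 3.

If $\Lambda=\{a,b\}\subset\{1,2,3\}$, then by (3.1) $dy$ maps the tangent sectors at $p$ and $p'$ isomorphically onto the same sector. So the images overlap.

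For the other cases, let $\ell\in\mathcal L\setminus\{0\}$ vanish at $X(p)$ and on $\nu_i$ for all $i\in\Lambda$. Then $f$ is $G_\Lambda$-invariant, and $f\not\equiv0$ by Claim 2. At each of $p$ and $p'$, its leading term is therefore a real multiple of $\operatorname{Re}\zeta^{mk}$ for some $k\ge1$. Exactly $k$ nodal arcs enter the interior of $\Sigma$ there, in directions symmetric about the bisector of the sector. By Claim 3, $y$ maps each arc monotonically into the great circle $\{\ell=0\}$. The image starts at $y(p)$ and leaves in one of two directions. It suffices to find two arcs whose images leave in the same direction.

If $\Lambda\subset J$, then $\ell$ ranges over a plane. We choose it so that the coefficient of $\operatorname{Re}\zeta^m$ at $p$ vanishes. There are then at least two arcs at $p$ and one at $p'$, and two of the three share a direction.

Finally let $\Lambda=\{a\}$ or $\{a,j\}$, with $a\le3$ and $j\in J$. By (3.1), the kernel of $\ell$ in $V/W$ has basis $Y(p),\nu_a$. The unit tangents of the nodal arcs at $p$ add up to a positive multiple of the bisector. The map $dY$ sends the bisector to a positive multiple of $\nu_a$. So the image of some arc leaves $y(p)$ toward $\nu_a$. The same holds at $p'$. This proves the claim.

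By Claims 1 and 3, $X$ has no branch points, so it is a minimal immersion. The stabilizer of $X(p)$ is $G_{\Lambda(p)}$. With Claim 4, this shows that $X$ is a proper embedding of $\hat\Sigma$ and that $X^{-1}(K)=\Sigma$. A linear function vanishing on the image also vanishes on every $\nu_i$, and so is zero by Lemma 2.1.

We turn to the second part. For a triangular type $P$, let $\mu(P)$ be the supremum of $E(\Sigma)$ over conformal structures of type $P$. Then $0<\mu(P)\le\operatorname{Area}(T)$. We prove that $\mu(P)$ is attained, by induction on the *complexity* $3b+v$. Here $b$ counts boundary circles and $v$ counts corners.

Let $\Sigma_k$ be a maximizing sequence. Double each $\Sigma_k$ across its boundary, puncture it at the corners, and give it the complete hyperbolic metric. If the lengths of closed geodesics stay bounded below, a subsequence converges in moduli space ([Mu], [Be]). A quasiconformal map changes energy by at most its dilatation as a factor, so the limit attains $\mu(P)$.

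Otherwise, along a subsequence, the collar lemma [Bu] gives necks in $\Sigma_k$ of length $L_k\to\infty$. Their cross-sections are essential. That is, a closed cross-section does not bound a disk, and an arc does not cut off a disk with fewer than two corners.

Replace the neck by two half-infinite necks, and add a point at the end of each. We obtain one or two labeled surfaces, each of smaller complexity. To see this, note that a nonseparating arc removes one circle and adds at most two corners. In the separating case, each piece loses a circle or at least two corners, and gains at most one corner.

At most one piece carries all three labels $1,2,3$. This needs checking only for an arc with both ends on the outer circle. In that case some $I_a$ contains neither end in its interior, so the label $a$ appears on one side only. A piece that carries all three labels still has them in three consecutive blocks on one circle.

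On a piece that misses a label $i$, the constant map $v_i$ is admissible. On a piece with all labels, which is then triangular, take a minimizer. In each outer third of the original neck there is a cross-section on which these maps have $\int|\partial_\theta X|^2=O(1/L_k)$. Apply Lemma 2.4 there, and join the two resulting points of $F$ linearly along the remaining neck. This gives an admissible map on $\Sigma_k$, at an extra cost of $O(1/L_k)$.

Since $\mu(P)>0$, one piece must have all labels. Passing to a subsequence, its type $P'$ is fixed, and
$$\mu(P)\le\mu(P').\tag{3.2}$$
The next claim contradicts (3.2) and completes the induction.

*Claim 5:* $\mu(P)>\mu(P')$.

*Proof of claim:* Put $\mu'=\mu(P')$. By induction it is attained by some $\Sigma'$. The type $P$ is recovered by attaching a neck in one of two ways:

(i) the neck joins two distinct points $p,p'$ of $\Sigma'$;

(ii) the neck joins a point $p\in\Sigma'$ to a point $p''$ of another labeled surface $\Sigma''$.

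In case (ii) we may assume that $\Sigma''$ has a label $j_0\notin\Lambda(p)$. Suppose it does not, so that $p$ and $p''$ are boundary points. If the circle through $p''$ has at most two edges, then $P$ is just $P'$ with additional boundary circles. These can be attached at an interior point instead. Otherwise $\Lambda(p)=\{i,j\}$, and that circle has the word $(ij)^r$ with $r\ge2$. We get the same type by changing this word to $(ij)^{r-1}$ and attaching at a point of the edge labeled $i$ next to $p$.

Fix a conformal structure on $\Sigma''$. Identify punctured neighborhoods of the two attaching points with half-infinite necks, cut each at length $L$, and glue. This gives a surface $\Sigma_L$ of type $P$ with a neck $[0,2L]\times\Theta$, whose end $s=0$ is on the side of $p$. Choose $\gamma_t$ on $\Sigma'$ as in Lemma 2.3, with $B$ away from the necks, and use it on $\Sigma_L$ as well. Put
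$$e'(t)=E(\Sigma',\gamma_t),\qquad e_L(t)=E(\Sigma_L,\gamma_t).$$
Assume the claim is false. Then $e_L(t)\le\mu'=e'(0)$ for all $L$ and $t$.

Consider any minimizer for $e_L(t)$, and let $0\le s\le L$. In case (i), let $\phi(s)$ be its energy on $[s,2L-s]\times\Theta$. In case (ii), let $\phi(s)$ be all of its energy beyond $\{s\}\times\Theta$, including the part in $\Sigma''$. Discard that region and apply Lemma 2.4. The result is an admissible map on $\Sigma'$, so for almost every $s$
$$e'(t)\le e_L(t)-\phi(s)-C_0\frac{d\phi}{ds}(s).$$
Integrating, and using $\phi(0)\le e_L(t)$, we find
$$0\le\phi(s)\le e_L(t)-e'(t)+\mu'\exp(-s/C_0).\tag{3.3}$$

Taking $t=0$ and $s=L$ gives $e_L(0)\ge\mu'-\mu'\exp(-L/C_0)$. Let $t_L$ maximize $e_L(t)-|t|^2$ on a fixed small closed ball about $0$. Then
$$|t_L|^2\le e_L(t_L)-e_L(0)\le\mu'\exp(-L/C_0).$$
For large $L$ the point $t_L$ is interior, and Lemma 2.3 gives a minimizer $X_L$ with $D(X_L)=2t_L\to0$. Also $e_L(t_L)-e'(t_L)\le e'(0)-e'(t_L)=O(|t_L|)$. So for $X_L$, inequality (3.3) becomes
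$$\phi(s)\le C\exp(-2\beta s),\qquad0\le s\le L,$$
with $C,\beta>0$ independent of $L$.

Let $A_L(s)$ be the average of $X_L$ over $\{s\}\times\Theta$. On a unit length of the neck, $A_L$ varies by at most a constant times the square root of the energy there. Summing these bounds, for $s\le L$ we obtain
$$\begin{aligned}|A_L(s)-A_L(2L-s)|&\le C\exp(-\beta s)&&\text{in case (i)},\\ |A_L(s)-A_L(2L)|&\le C\exp(-\beta s)+CL\exp(-\beta L)&&\text{in case (ii)}.\end{aligned}\tag{3.4}$$
In case (ii), the energy on the fixed part of $\Sigma''$ tends to zero. By the Poincaré and trace inequalities, the distance from $A_L(2L)$ to $F_{j_0}$ tends to zero.

A subsequence of the $X_L$ converges weakly, on compact subsets of $\Sigma'$ minus the attaching points, to a bounded map $X$ of energy at most $\mu'$. It is admissible on $\Sigma'$, and hence is a minimizer. No energy is lost, so the convergence is strong on $B$ and $D(X)=0$. By Lemma 2.3, $X$ is weakly conformal.

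Now let $L\to\infty$ and then $s\to\infty$ in (3.4). In case (i) we get $X(p)=X(p')$, contrary to Claim 4. In case (ii) we get $X(p)\in F_{j_0}$, contrary to Claim 1. This proves the claim.

So $\mu(P)$ is attained. Lemma 2.3, with $c=0$, gives a weakly conformal minimizer for the maximizing structure. By the first part it is a minimal embedding, and the area of $X(\Sigma)$ is $\mu(P)\le\operatorname{Area}(T)$. If equality held, the conformal map into $T$ used in Lemma 2.2 would be a minimizer. That map lies in $F_4$, contrary to Claim 1. $\square$

**Remark.** The map $y$ can be identified with the orthogonal projection of the surface to the plane of $T$. So in every codimension, the interior of the fundamental piece is a graph over that plane.

## 4. Minimal Surfaces Based on Coxeter Tetrahedra

Let $n=3$, so that $T=F_4$. Any face of $K$ can play this role. A triangular type is determined by the following data:

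- the number $k_0$ of inner circles, all labeled $4$;
- for $a=1,2,3$, the number $k_a$ of edges labeled $4$ that lie between two edges labeled $a$;
- for $a=1,2,3$, a number $\epsilon_a\in\{0,1\}$, recording whether an edge labeled $4$ separates the other two blocks.

After reflection, the edges labeled $4$ are the waists of handles. They lie in the interior, along the sides, and at the vertices of $F_4$, respectively. Theorem 3.1 takes the following form.

**Theorem 4.1.** *Let $K$ be a compact Coxeter tetrahedron in $S^3$, $\mathbb R^3$ or $\mathbb H^3$, and let $F_4$ be any face. Every choice of the $k_a$ and $\epsilon_a$, not all zero, is realized by a connected, properly embedded, $G$-invariant minimal surface. Its area in $K$ is less than the area of $F_4$.*

For $k_0=0$ the piece is a polygon with $3+2(k_1+k_2+k_3)+\epsilon_1+\epsilon_2+\epsilon_3$ sides. This takes every value $N\ge4$.

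**Example.** Let $K=\{0\le z\le y\le x\le\frac12\}\subset\mathbb R^3$, with $F_1,\dots,F_4$ in the planes $z=0$, $y=z$, $x=y$ and $x=\frac12$. By (2.1), the surface in $\mathbb R^3/\mathbb Z^3$ has genus
$$1-24\chi_0=7\epsilon_1+9\epsilon_2+3\epsilon_3+12(k_1+k_2)+18k_3+24k_0,$$
and its area is less than $6$. Taking only $\epsilon_1$, $\epsilon_2$ or $\epsilon_3$ nonzero gives the types of Schoen's I-WP surface, the Neovius surface, and the Schwarz P surface. Their handles can thus be combined freely, and any number of further handles added, while keeping embeddedness and the full cubic symmetry.

There is a description of these polygons that does not single out a face. Call a labeled disk with all four labels *composite* if some arc joining two edges cuts it into two disks, each having all four labels. Otherwise call it *prime*.

**Theorem 4.2.** *In every compact Coxeter tetrahedron, every prime polygon is the fundamental piece of an embedded minimal surface.*

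**Proof.** We show that a prime word is triangular. Take a shortest subword containing all four letters. It has the form $a\,w\,d$, where $w$ alternates in the other two letters $b$ and $c$. The complementary subword from $d$ to $a$, ends included, must miss a letter. We may assume it misses $c$.

Suppose $c$ occurs only once, and cut the cyclic word open there. To each of $a,b,d$ assign the interval from its first to its last occurrence. If these intervals met pairwise, they would have a common position. Cutting at that position and at $c$ would show that the word is composite. So two of the intervals are disjoint, and those two letters together with $c$ form three consecutive blocks.

Otherwise $w$ contains $cbc$. If an $a$ preceded a $d$ in the complementary subword, we could cut at that $a$ and at this $b$. Both pieces would then have all four letters. So every $d$ precedes every $a$, and $c,d,a$ form three consecutive blocks. $\square$

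**Remark.** The two pieces of a composite $N$-gon have $N+2$ edges in total, so $N\ge6$. Hence every pentagon with four labels is prime. The case $N=5$, $\kappa=1$ of Theorem 4.2 is the conjecture of [BHS] for groups of rank four. We do not decide whether the composite hexagon $123432$ occurs.

## 5. Surfaces of Higher Codimension

Periodic minimal surfaces in $\mathbb R^n$ with Weyl group symmetry were studied by Nagano and Smyth [NaSm]. Embedded examples based on the cube were found by Große-Brauckmann and Kürsten [GrKu]. Theorem 3.1 gives embedded $n$-periodic examples for every irreducible affine Weyl group, with unbounded genus and bounded area in a fixed torus. It also applies to the compact Coxeter simplices of $\mathbb H^4$.

In spheres, Bryant [Br] showed that every compact Riemann surface has a conformal minimal immersion into $S^4$. The surfaces below are embedded, closed, orientable and linearly full, and their areas are bounded independently of the genus.

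**Theorem 5.1.** *Let $n\ge4$, $N\ge n+1$ and $g=1+2^{n-2}(N-4)$. Then $S^n$ contains at least*
$$\frac{2^{N-n-2}}{N\,\big(168(g-1)\big)^{n+1}}$$
*pairwise noncongruent, linearly full, embedded minimal surfaces of genus $g$ and area less than $2^n\pi$.*

**Proof.** Let $K$ be an orthant, so that $|G|=2^{n+1}$ and $\operatorname{Area}(T)=\pi/2$. Begin a word with $2,3,\dots,n+1,1$. Continue it to length $N$ with letters from $\{1,4,5\}$, each different from its predecessor. These $2^{N-n-1}$ words are triangular, and they represent at least $2^{N-n-2}/N$ types. Theorem 3.1 and (2.1) give surfaces with the stated genus and area.

The symmetry group of a linearly full surface acts faithfully on it. By Hurwitz's theorem its order is at most $168(g-1)$. The type is determined by the surface together with the ordered list of its symmetries $s_1,\dots,s_{n+1}$. So at most $(168(g-1))^{n+1}$ types give surfaces in any one congruence class. $\square$

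**Theorem 5.2.** *For every sufficiently large $g$, there are linearly full embedded minimal surfaces of genus $g$ in $S^4$ with area less than $60\pi$, and in $S^5$ with area less than $420\pi$.*

**Proof.** In $S^4$, take $m_{14}=3$, $m_{25}=5$, and all other $m_{ij}=2$. Then $|G|=120$ and $\operatorname{Area}(T)=\pi/2$. Start with the word $14253$. The substitutions
$$1\to141,\qquad2\to252,\qquad3\to3453,$$
applied to one letter at a time, keep the word triangular. By (2.1) they increase the genus by $40$, $48$ and $45$. These numbers have no common factor, so every sufficiently large genus is reached.

In $S^5$, add a sixth facet with $m_{36}=7$, orthogonal to the other facets. Now $|G|=840$, and again $\operatorname{Area}(T)=\pi/2$. Start with $142536$. The same three substitutions and $3\to363$ increase the genus by $280$, $336$, $315$ and $360$. These numbers also have no common factor. $\square$
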